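\documentclass{article}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cL{{\mathcal L}}
\def\cD{{\mathcal D}}
\def\Res{\mathop{\rm Res}\nolimits}
\def\pf{\noindent{\it Proof.} }
\def\qed{\hfill$\square$\medskip}

\begin{document}

\title{The Moutard transformation and the maximal multiplicity of eigenvalues
of two-dimensional Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note uses iterated Moutard transformations to determine, up to a
logarithmic term, how large the kernel of a two-dimensional
Schr\"odinger operator $L=-\Delta+u$ with a given number of negative
eigenvalues can be. Let $M$ be a closed connected oriented Riemannian
surface of genus $\gamma$, and let $u$ be real. If $L$ has $N$ negative
eigenvalues and a kernel of dimension $m\ge1$, we prove that
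$$
m\le N+2+216\,\gamma\log m .
$$
Number the eigenvalues $\lambda_1<\lambda_2\le\dots$, and let $m_k(M)$
be the largest multiplicity of $\lambda_k$ over all smooth potentials.
We obtain
$$
m_k(M)=k+O(\log k),\qquad k\to\infty,
$$
for every such surface. The upper bound applies in particular to the
Laplace--Beltrami operator, and the case $\gamma=1$ includes doubly
periodic potentials on the plane.

The multiplicity problem goes back to Cheng \cite{Ch}. Besson \cite{Be}
proved that $m_k\le 2k+4\gamma-1$, and Nadirashvili \cite{Na} lowered
this to $2k+2$ for the torus and to $2k+4\gamma-3$ for $\gamma\ge2$.
S\'evennec \cite{Se} improved the bound for $k=2$ by an argument of
Borsuk--Ulam type; see \cite{BH} for a survey. On the sphere the bound
$2k-3$ of \cite{HHN} was recently replaced by the exact value $m_k=k$,
$k\ge3$, by Chen, Long and Zhang \cite{CLZ}. In positive genus the
published bounds known to us all have the leading term $2k$.

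Our tool is the double Moutard transformation, by which Taimanov and
Tsarev \cite{TT} constructed fast decaying potentials with
multidimensional $L_2$-kernel. Its use for bounding multiplicities is
due to \cite{CLZ}. It is shown there that on the sphere a variation of
its free parameter preserves $N$ and $m$, and that negative directions
concentrate at the points where the potential becomes singular. We
borrow this mechanism, as well as the removal of degenerate points and
the use of measures concentrating at extrema. In positive genus the
transformation is multivalued for most pairs of solutions, and it may
destroy a part of the kernel. The new step is to keep the singular
limit, together with the poles of its solutions, and to transform it
again. A computation in the cohomology of a Grassmannian shows that
$O(\log m)$ such steps suffice.

All functions below are real unless stated otherwise. Put
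$[\varphi,\psi]=*(\varphi\,d\psi-\psi\,d\varphi)$. Then
$d[\varphi,\psi]=(\psi L\varphi-\varphi L\psi)\,dA$, so this form is
closed for two solutions of $L\varphi=0$. Let $\omega_1,\omega_2$ be
independent solutions in a domain, let $\Omega$ be their span, and let
$d\tau=[\omega_1,\omega_2]$ with $\tau$ nowhere zero. The scheme of
\cite{TT} gives the potential and the functions
$$
\widetilde u=u-2\Delta\log|\tau|,\qquad
\widetilde\omega_i=\omega_i/\tau .
$$
If $L\varphi=0$ and $da_i=[\omega_i,\varphi]$, we call
\begin{equation}\label{mou}
\widetilde\varphi=\varphi+\frac{\omega_1a_2-\omega_2a_1}{\tau}
\end{equation}
a transform of $\varphi$. It is defined up to an element of
$\widetilde\Omega=\Omega/\tau$, and the transforms of elements of
$\Omega$ lie in $\widetilde\Omega$. A unimodular change of the basis
$\omega_1,\omega_2$ does not affect the transformation. We recall its
properties.

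\begin{lemma}\label{l1}
The functions $\widetilde\omega_i$ and $\widetilde\varphi$ are
annihilated by $\widetilde L=-\Delta+\widetilde u$. We have
$[\widetilde\omega_i,\widetilde\varphi]=d(a_i/\tau)$, and
$[\widetilde\varphi,\widetilde\psi]-[\varphi,\psi]$ is exact. The
inverse transformation is defined by
$\widetilde\omega_1,\widetilde\omega_2$ and $-1/\tau$.
\end{lemma}

\pf Since $*d\tau=\omega_2d\omega_1-\omega_1d\omega_2$, we have
\begin{equation}\label{lap}
\Delta\tau\,dA=-2\,d\omega_1\wedge d\omega_2 .
\end{equation}
Hence $\omega_i\Delta\tau=2\nabla\omega_i\cdot\nabla\tau$, which is the
equation $\widetilde L\widetilde\omega_i=0$. The identity
$\varphi\,d\tau+\omega_1da_2-\omega_2da_1=0$ gives
$d(\tau\widetilde\varphi)=\tau\,d\varphi+a_2d\omega_1-a_1d\omega_2$. Let
$da_i'=[\omega_i,\psi]$. Substituting into
$\tau^2[\widetilde\varphi,\widetilde\psi]=
[\tau\widetilde\varphi,\tau\widetilde\psi]$ we get
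$$
[\widetilde\varphi,\widetilde\psi]=[\varphi,\psi]
+d\,\frac{a_2a_1'-a_1a_2'}{\tau}.
$$
Taking $\psi=0$ and constant $a_i'$ gives the formula for
$[\widetilde\omega_i,\widetilde\varphi]$. This form is closed, so
$\widetilde L\widetilde\varphi=0$. The last assertion follows by
substituting the primitives $a_i/\tau$ into (\ref{mou}). \qed

{\sc Operators with dipoles.} We allow $u$ to be smooth only outside a
finite set $X$, with $u=O(r^{\delta-2})$ near each $y\in X$ for some
$\delta\in(0,1)$. Here $z=re^{i\theta}$ is a conformal coordinate
centred at $y$. Let $P_y$ be the space of germs of solutions in a
punctured neighbourhood of $y$ that grow at most like a power of $1/r$,
and let $B_y\subset P_y$ consist of the bounded germs. By interior
estimates, $\varphi=O(r^a)$ implies $\nabla\varphi=O(r^{a-1})$. The next
lemma is a standard variant of the Hartman--Wintner theorem \cite{HW}.

\begin{lemma}\label{l2}
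After $\delta$ is decreased, every nonzero $\varphi\in P_y$ satisfies
$$
\varphi=h+O(r^{n+\delta}),\qquad
\nabla\varphi=\nabla h+O(r^{n+\delta-1}),
$$
where $h\ne0$ and either $h={\rm Re}\,(cz^n)$ with
$n\in{\mathbb Z}\setminus\{0\}$, $c\in\C$, or $h=c+c'\log r$ and $n=0$.
Every such $h$ occurs.
\end{lemma}

\pf For non-integer $a$ the Laplacian in a punctured disc has a right
inverse $T$ taking $O(r^{a-2})$ to $O(r^a)$, with norm bounded
independently of the radius. It is the logarithmic potential with
finitely many terms of the expansion of its kernel subtracted. If
$\varphi=O(r^a)$ and $a+\delta\notin{\mathbb Z}$, then
$\varphi-T(u\varphi)$ is harmonic, so $\varphi$ is a finite sum of terms
$h$ plus $O(r^{a+\delta})$. Repeating this, we reach a first nonzero
term, because a solution vanishing to infinite order is zero
\cite[Theorem 17.2.6]{Ho}. Interior estimates give the gradient bound.
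Conversely, $\varphi=h+T(u\varphi)$ is solved by contraction in a small
disc. \qed

We call $n$ the order and $h$ the leading term of $\varphi$. On $P_y$
consider the skew form $\Res(\varphi,\psi)=\oint[\varphi,\psi]$, the
integral being taken around $y$. It vanishes if the sum of the orders is
positive. If the sum is zero, it is computed from the leading terms:
\begin{equation}\label{res}
\Res({\rm Re}\,cz^n,{\rm Re}\,c'z^{-n})=-2\pi n\,{\rm Re}\,(cc'),\qquad
\Res(1,\log r)=2\pi .
\end{equation}
A {\it condition} at $y$ is a subspace $S_y\subset P_y$ such that
$S_y=S_y^\perp$ with respect to $\Res$ and $S_y/(S_y\cap B_y)$ is
finite-dimensional. By Lemma \ref{l2} and (\ref{res}), $B_y$ is a
condition; we call it {\it regular}. A condition is a {\it dipole} if
all its germs are $O(1/r)$ and $\dim S_y/(S_y\cap B_y)=2$. For a dipole,
\begin{equation}\label{three}
\dim S_y/\{\varphi\in S_y:\ \varphi=O(r^2)\}\le3 .
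\end{equation}
Indeed, by (\ref{res}) the leading terms of orders $-1$ and $1$ together
contribute at most two dimensions, and those of order $0$ at most one.

An {\it operator} $\cL$ will mean a potential together with conditions
$S_y$, $y\in X$. Let $\cD$ be the space of smooth functions on
$M\setminus X$ with germs in the $S_y$. For $p\in\cD$ the function $Lp$
vanishes near $X$, and $\int pLp'=\int p'Lp$ on $\cD$ by Green's
formula. On $H=H^1(M)+\cD$ define
\begin{equation}\label{form}
Q(f+p)=\int\left(|\nabla f|^2+uf^2+2fLp+pLp\right)dA,\qquad
f\in H^1,\ p\in\cD .
\end{equation}
This does not depend on the decomposition. Indeed, any
$w\in H^1\cap\cD$ has bounded germs, so
$\int(\nabla f\cdot\nabla w+ufw)=\int fLw$, and it remains to use the
symmetry just noted.

The space $H$ is a finite-dimensional extension of $H^1$, and
$u\in L_a$ for some $a>1$. So $Q$ is coercive up to a compact
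perturbation. Let $N(\cL)$ be its negative index. Its null space is
$$
\ker\cL=\{\varphi\in\cD:\ L\varphi=0\}.
$$
To see this, let $\varphi=f+p$ be a null vector. Testing against $H^1$
gives $Lf=-Lp$, so $L\varphi=0$ outside $X$ and $f$ is bounded. Testing
against $p'\in\cD$ gives $\int\varphi Lp'=0$, which means that the germs
of $\varphi$ lie in $S_y^\perp=S_y$. The converse is clear.

Put $m(\cL)=\dim\ker\cL$. Adding to $X$ a point with the regular
condition changes neither $H$ nor $Q$. If all conditions are regular,
$N$ and $m$ have their usual meaning. If every condition is regular or a
dipole, we call $\cL$ an {\it operator with dipoles} and put
$$
\rho(\cL)=m(\cL)-b,
$$
where $b$ is the number of dipoles.

{\sc General reduction scheme.} Let $\cL$ be an operator with dipoles.
We call a pair of independent functions $\omega_1,\omega_2\in\ker\cL$
{\it admissible} if

(a) $[\omega_1,\omega_2]=dW$ for a function $W$ on $M\setminus X$;

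(b) for every dipole $y$, the span $\Omega$ of the pair contains a
nonzero function which is $O(r^2)$ at $y$.

\noindent
The function in (b) may depend on $y$. Put $e=1$ at the dipoles and
$e=0$ at all other points. At any given point of $M$ we can rotate the
basis so that
\begin{equation}\label{tame}
\omega_1=O(r^{-e}),\qquad \omega_2=O(r^{e+1}).
\end{equation}
Hence $dW=O(1)$ and, by (\ref{lap}), $\Delta W=O(1/r)$. In particular
$W$ extends to a Lipschitz function on $M$.

\begin{lemma}\label{l3}
If $y$ is a local minimum of $W$, then all nonzero elements of $\Omega$
have the same order $n=n_y\ge e+1$ at $y$, and
$$
W-W(y)=\kappa r^{2n}+O(r^{2n+\delta}),\qquad\kappa>0,
$$
with the corresponding expansions for $\nabla W$ and $\Delta W$. In
particular, $W$ attains its minimum at finitely many points.
\end{lemma}

\pf Choose a basis of $\Omega$ with independent leading terms $h_1,h_2$
of orders $n_1\le n_2$. By (\ref{tame}), $n_1\ge-e$ and $n_2\ge e+1$.
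Write $h_i=R_i(r)\Theta_i(\theta)$ with $R_i>0$ for small $r$. Then
$$
r\,\partial_rW=R_1R_2\,(\Theta_2\Theta_1'-\Theta_1\Theta_2'+o(1)).
$$
If $n_1<n_2$, then $|n_1|\ne n_2$, so
$\Theta_2\Theta_1'-\Theta_1\Theta_2'$ is nonzero and has mean zero. Then
$W$ decreases along a ray issuing from $y$, which is impossible. Thus
$n_1=n_2=n$, and $[h_1,h_2]=\kappa\,d(r^{2n})$ with $\kappa\ne0$. The
expansions follow from Lemma \ref{l2} and (\ref{lap}), and $\kappa>0$
since $y$ is a minimum. \qed

\begin{lemma}\label{l4}
Suppose that for an admissible pair $W$ attains its minimum at $j$
points. Then there are an operator with dipoles $\cL'$ and an integer
$G\ge j$ such that
$$
N(\cL')\le N(\cL)+2\gamma-G,\qquad
\rho(\cL')\ge\rho(\cL)-4\gamma-G .
$$
\end{lemma}

\pf Normalize $W$ by $\min W=-1$. Let $Y$ be the set where the minimum
is attained, add $Y$ to $X$, and put $G=\sum_{y\in Y}(2n_y-1)$.

{\it Step 1. The deformation.} For $0\le t\le1$ put
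$$
\tau_t=1+tW,\quad u_t=u-2\Delta\log\tau_t,\quad
\Omega_t=\Omega/\tau_t,\quad
\varphi_t=\varphi+t\,\frac{\omega_1a_2-\omega_2a_1}{\tau_t},
$$
and $L_t=-\Delta+u_t$. For $t>0$ this is the transformation defined by
the pair $\sqrt t\,\omega_i$. Near points where $\tau_t>0$ we have
$u_t-u=O(1/r)$. At $y\in Y$ Lemma \ref{l3} gives
$\Delta\log\tau_1=O(r^{\delta-2})$, since $\log r$ is harmonic. So all
the $u_t$ belong to our class.

Let $S_y^t$ be the space of all transforms $\varphi_t$ of germs
$\varphi\in S_y$, with arbitrary constants in $a_i$. By Lemma \ref{l1},
the transformation is an isomorphism
$\Omega^\perp/\Omega\to\Omega_t^\perp/\Omega_t$ of spaces of germs which
preserves $\Res$. Since $\Omega\subset S_y=S_y^\perp$, it follows that
$\Omega_t\subset S_y^t=(S_y^t)^\perp$.

Suppose that $\tau_t(y)>0$, and use the basis (\ref{tame}). If
$\varphi\in S_y$ is bounded, we can take $a_2=O(r^{e+1})$ and
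$a_1=O(r^{-e}|\log r|)$, and then $\varphi_t$ is bounded. The same holds
for the inverse transformation. Choose a basis $\varphi^1,\dots,\varphi^l$
of $S_y$ modulo $\Omega+(S_y\cap B_y)$. It follows that the germs
\begin{equation}\label{basis}
\varphi^1_t,\dots,\varphi^l_t,\quad\mbox{together with }\omega_1/\tau_t
\mbox{ if }\omega_1\mbox{ is unbounded},
\end{equation}
form a basis of $S_y^t$ modulo bounded germs. If $e=1$, every
$\varphi\in S_y$ has $a_2=O(1)$ and $a_1=O(r^{-2})$, so
$\varphi_t=O(1/r)$. Thus regular conditions remain regular and dipoles
remain dipoles.

Now let $t=1$ and $y\in Y$. For bounded $\varphi$ we can take
$a_i=O(r^{n_y})$, and then $\varphi_1$ is bounded. So $S_y^1$ modulo
bounded germs is spanned by $\Omega_1$ and $2e$ further germs, and has
dimension at most $2+2e$. If $n_y=1$, then $e=0$ and the nonzero
elements of $\Omega_1$ have order $-1$, so $S_y^1$ is a dipole. We have
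defined operators $\cL_t$, $0\le t\le1$, with $\cL_0=\cL$.

{\it Step 2. Cuts.} Choose disjoint smooth simple closed curves
$c_1,\dots,c_\gamma$ avoiding $X$ whose complement $M'$ is connected and
of genus zero. Let $\cD_t^*$ consist of the smooth functions on
$M'\setminus X$ which have germs in the $S_y^t$ and coincide, near each
side of each cut, with some element of $\Omega_t$. The form
$[\omega_1/\tau_t,\omega_2/\tau_t]=dW/\tau_t^2$ is exact, so
$\int pL_tp'$ is symmetric on $\cD_t^*$. As before, formula (\ref{form})
defines a form $Q_t^*$ on $H_t^*=H^1(M)+\cD_t^*$. The functions without
jumps have codimension $2\gamma$ in $H_t^*$, and on them $Q_t^*$ is the
form of $\cL_t$. So the index $N_t^*$ of $Q_t^*$ satisfies
\begin{equation}\label{ind}
N(\cL_t)\le N_t^*\le N(\cL_t)+2\gamma .
\end{equation}

Test a null vector against $H^1$ and then against $\cD_t^*$, as above.
We find that the null space $K_t$ of $Q_t^*$ consists of the solutions
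$\varphi$ of $L_t\varphi=0$ on $M'\setminus X$ with three properties:

(i) the germs of $\varphi$ lie in the $S_y^t$;

(ii) $\varphi$ extends as a solution across each cut from either side,
and the two extensions differ by an element of $\Omega_t$;

(iii) the forms $[\omega_i/\tau_t,\varphi]$ have zero periods along the
cuts.

\noindent
For $\varphi\in K_0$ the forms $[\omega_i,\varphi]$ are exact on the
planar surface $M'\setminus X$, so $\varphi_t$ is defined there. It
satisfies (i) by definition and (iii) by Lemma \ref{l1}. Its jumps are
transforms of the jumps of $\varphi$, so it satisfies (ii). The same
argument applies to the inverse transformation. Hence
$K_0/\Omega\cong K_t/\Omega_t$, and $\dim K_t$ is constant on $[0,1]$.

The space $K_t\cap\ker\cL_t$ has codimension at most $2\gamma$ in $K_t$
(no jumps) and in $\ker\cL_t$ (no periods). Therefore
\begin{equation}\label{nul}
m(\cL_1)\ge m(\cL)-4\gamma .
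\end{equation}

{\it Step 3. The index for $t<1$.} Multiply the germs (\ref{basis}) by
fixed cut-off functions near the points of $X$, and multiply
$\omega_1/\tau_t$, $\omega_2/\tau_t$ by fixed cut-off functions on one
side of each cut. This gives a basis of a complement of $H^1$ in
$H_t^*$, and identifies all the $H_t^*$, $0\le t<1$, with one Hilbert
space. The forms $Q_t^*$ on it are coercive up to compact perturbations.
They are norm continuous in $t$, because $u_t$ is continuous in $L_a$
for some $a>1$. Their nullity is constant, hence so is their index:
$N_t^*=N_0^*$ for $t<1$.

{\it Step 4. The limit $t\to1$.} Take a subspace of dimension $N_1^*$
on which $Q_1^*$ is negative, with a basis $f^\nu+p^\nu$. We may assume
that each $p^\nu$ is a sum of cut-off germs from the $S_y^1$ and cut-off
elements of $\Omega_1$ at the cuts. By density we may assume that each
$f^\nu\in H^1$ vanishes near $X$. Replacing the value $1$ of the
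parameter by $t$ in the formulas for these germs and elements, we obtain
$p^\nu_t\in\cD_t^*$. The functions $L_tp_t^\nu$ vanish in a fixed
neighbourhood of $X$, and away from $X$ everything converges smoothly.
So the Gram matrix of the functions $f^\nu+p_t^\nu$ with respect to
$Q_t^*$ is negative definite for $t$ close to $1$.

Further negative directions arise at each $y\in Y$, as in \cite{CLZ}.
Let $n=n_y$. We have $\tau_t=1-t+t\tau_1$. Put $z=\varepsilon\zeta$,
where $t\kappa\varepsilon^{2n}=1-t$. By Lemma \ref{l3}, the potential in
the coordinate $\zeta$ tends to $-2\Delta\log(1+|\zeta|^{2n})$ locally
uniformly in $\C\setminus\{0\}$. For $\zeta=e^{x+i\theta}$ the limiting
form is that of the operator
$$
-\partial_x^2-\partial_\theta^2-\frac{2n^2}{\cosh^2nx}
$$
on the cylinder. This operator has the eigenfunctions
$e^{il\theta}/\cosh nx$ with eigenvalues $l^2-n^2$, which are negative
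for $|l|<n$. Cutting off their real and imaginary parts, we get a
negative space of dimension $2n-1$ for $Q_t^*$, supported in an annulus
that shrinks to $y$.

By (\ref{form}), for $t$ close to $1$ these spaces are
$Q_t^*$-orthogonal to each other and to the functions $f^\nu+p_t^\nu$.
Hence $N_t^*\ge N_1^*+G$. With Step 3 and (\ref{ind}) this gives
$N(\cL_1)\le N(\cL)+2\gamma-G$.

{\it Step 5. Degenerate minima.} Let $\cL'$ be obtained from $\cL_1$ by
imposing the regular condition at all $y\in Y$ with $n_y\ge2$. It is an
operator with dipoles. Its form is a restriction of the form of $\cL_1$,
so $N(\cL')\le N(\cL_1)$. Each of these points lowers the dimension of
the kernel by at most $2+2e$ and removes $e$ of the old dipoles. So it
lowers $\rho$ by at most $2+e\le 2n_y-1$. Each point with $n_y=1$ adds
one dipole. Together with (\ref{nul}) this gives
$\rho(\cL')\ge\rho(\cL)-4\gamma-G$. \qed

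{\sc Choice of the pair.} Lemma \ref{l4} lowers $\rho-N$ by at most
$6\gamma$, whatever the value of $j$. We therefore look for a pair with
many minima.

\begin{lemma}\label{l5}
Let $\cL$ be an operator with dipoles and $\rho=\rho(\cL)\ge12\gamma+3$.
Then there is an admissible pair for which $W$ attains its minimum at
more than $(\rho-12\gamma)/36$ points.
\end{lemma}

\pf Let $q$ be the largest power of $2$ with $3q\le\rho$. Then
$q>\rho/6>2\gamma$. Let $j\ge0$ be the largest integer with
$2\gamma+6j<q$. Since $j+1>(\rho-12\gamma)/36$, it is enough to refute
the assumption that for every admissible pair the minimum is attained at
no more than $j$ points. Interchanging $\omega_1$ and $\omega_2$, we see
that the same would hold for the maximum.

Give $E=\ker\cL\cong\R^m$ a scalar product. Let $\Gamma$ be the
Grassmannian of planes $\Omega\subset E$, let $\xi$ be the tautological
bundle, and let $w_1,w_2$ be its Stiefel--Whitney classes. Cohomology is
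taken modulo $2$. For an orthonormal basis of $\Omega$ the form
$[\omega_1,\omega_2]$ depends only on the orientation of the plane and
changes sign with it. Its residues at $X$ vanish. Its periods over a
basis of cycles of $M$ define a section $\sigma_0$ of
$(\det\xi)^{\oplus2\gamma}$, whose zeros are the planes satisfying (a).

For a dipole $y$, let $U_y\subset\Gamma$ be the open set of planes
violating (b) at $y$. By (\ref{three}), over $U_y$ the bundle $\xi$
embeds in a trivial bundle of rank three. So the term of degree two in
$(1+w_1+w_2)^{-1}$ vanishes there:
\begin{equation}\label{sw}
w_1^2+w_2=0\quad\mbox{on }U_y .
\end{equation}

The admissible planes form a compact set $Z$. We construct a nowhere
zero section of $(\det\xi)^{\oplus6j}$ over $Z$. If $j=0$, then $Z$ is
empty, so let $j\ge1$. Embed $M$ in $\R^3$ and let $\Psi:M\to\R^K$ be
given by all monomials of degree less than $2j$. The images of at most
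$2j$ distinct points are linearly independent. Up to scaling, the
nonzero vectors $\sum_{i=1}^{2j}s_i\Psi(y_i)$ are parametrized by a
manifold of dimension $6j-1$. By Sard's theorem there is a linear map
$A:\R^K\to\R^{6j}$ which annihilates none of them.

Normalize $W$ to have mean zero. As $E$ is finite-dimensional, the
bounds (\ref{tame}) are uniform over $Z$. So the functions $W$ are
uniformly Lipschitz, and depend continuously in $C(M)$ on the oriented
plane. Let $\mu^\pm$ be the probability measures proportional to
$e^{\pm\lambda W}dA$, and put
$$
\sigma_1=\int_M A\Psi\,d(\mu^+-\mu^-).
$$
This is continuous and changes sign with the orientation, so it is a
section of $(\det\xi)^{\oplus6j}$ over $Z$. For large $\lambda$ it has
no zeros. Otherwise, take a convergent sequence of zeros with
$\lambda\to\infty$. Along a subsequence, $\mu^+$ and $\mu^-$ converge to
probability measures on the sets of maximum and minimum points of the
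limiting $W$. These sets are disjoint and have at most $j$ points each,
which contradicts the choice of $A$.

Extend $\sigma_1$ continuously to $\Gamma$. On the open set $U$ where
$(\sigma_0,\sigma_1)\ne0$ we have $w_1^{2\gamma+6j}=0$, hence
$w_1^{q-1}=0$. The set $U$ and the $b$ sets $U_y$ cover $\Gamma$. A
product of classes vanishing on the members of an open cover is zero, so
(\ref{sw}) gives
\begin{equation}\label{zero}
w_1^{q-1}(w_1^2+w_2)^b=0\quad\mbox{in }H^*(\Gamma).
\end{equation}

Write $H^*(\R P^{m-1}\times\R P^{m-1})=
{\mathbb F}_2[\alpha,\beta]/(\alpha^m,\beta^m)$. The pairs of orthogonal
lines form a hypersurface dual to $\alpha+\beta$. It maps to $\Gamma$,
and $w_1,w_2$ pull back to $\alpha+\beta$ and $\alpha\beta$. Pulling
(\ref{zero}) back and pushing it forward to the product, we obtain
\begin{equation}\label{poly}
(\alpha^q+\beta^q)(\alpha^2+\alpha\beta+\beta^2)^{b'}
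\in(\alpha^m,\beta^m)\quad\mbox{for all }b'\ge b .
\end{equation}
Take $b'$ divisible by $2q$ with $b\le b'<b+2q$. Then all exponents in
the second factor are divisible by $2q$. This factor contains
$\alpha^{b'}\beta^{b'}$, since it is homogeneous, symmetric, and equal
to $1$ at $\alpha=\beta=1$. So the product contains
$\alpha^{b'+q}\beta^{b'}$. But $b'+q<b+3q\le m$, which contradicts
(\ref{poly}). \qed

\begin{theorem}\label{t1}
Let $M$ be a closed connected oriented Riemannian surface of genus
$\gamma$. Let $u$ be real and smooth, except possibly at finitely many
points where $u=O(r^{\delta-2})$, $\delta>0$. If $L=-\Delta+u$, with form
domain $H^1(M)$, has $N$ negative eigenvalues and a kernel of dimension
$m\ge1$, then
$$
m\le N+2+216\,\gamma\log m .
$$
\end{theorem}

\pf We construct operators with dipoles $\cL^{(s)}$ and integers
$\rho_s\le\rho(\cL^{(s)})$, $N_s\ge N(\cL^{(s)})$. Start from $L$ with
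regular conditions, $\rho_0=m$ and $N_0=N$. As long as
$\rho_s\ge12\gamma+3$, Lemmas \ref{l5} and \ref{l4} give the next
operator, with
$$
\rho_{s+1}=\rho_s-4\gamma-G_s,\qquad N_{s+1}=N_s+2\gamma-G_s,\qquad
G_s>\frac{\rho_s-12\gamma}{36}.
$$
In particular $\rho_{s+1}\le\frac{35}{36}\rho_s$. So the process stops
at some $s$ with $\rho_s\le12\gamma+2$. Since $N_s\ge0$,
$$
m-N-6\gamma s=\rho_s-N_s\le12\gamma+2 .
$$
This proves the theorem for $\gamma=0$, and the case $m=1$ is trivial.
For $\gamma\ge1$ and $m\ge2$ it remains to check that $s+2\le36\log m$.
This is clear if $s=0$. If $s\ge1$, then
$15\le\rho_{s-1}\le(35/36)^{s-1}m$, so
$s\le1+36\log(m/15)\le36\log m-2$. \qed

Smooth potentials on $\R^2$ decaying as $|x|^{-2-\delta}$, such as those
of \cite{TT}, fall under the case $\gamma=0$ with one singular point at
infinity. For $\gamma=0$ the bound is $m\le N+2$. It is attained by the
round sphere with $N=1$, and for $N\ge2$ it is weaker by one than that
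of \cite{CLZ}.

{\sc Example.} We show that the coefficient of $N$ is optimal on every
$M$. For each $k\ge3$ there is a Schr\"odinger operator on $S^2$, with
smooth metric and smooth potential $u_0$, for which $N=k-1$ and $m=k$
\cite[Theorem 1.1 and Proposition 2.2]{CLZ}. We transplant it to $M$ by
the transversality method of Colin de Verdi\`ere \cite{CdV}, which is
also used in \cite{CLZ}. Let $\Phi=(\varphi_1,\dots,\varphi_k)$ be a
basis of its kernel.

First, the products $\varphi_i\varphi_l$, $i\le l$, are linearly
independent. This follows from Calabi's isotropy argument \cite{Ca}. Let
$B$ be a symmetric bilinear form with $B(\Phi,\Phi)\equiv0$, extended
complex bilinearly. We show by induction on $n$ that $B$ vanishes on all
pairs of derivatives of $\Phi$ of total order $n$. The case $n=1$ is
immediate. For $n\ge2$ the Leibniz rule reduces the claim to the
expressions $B(\Phi,\partial^a\bar\partial^{n-a}\Phi)$. If $0<a<n$, the
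equation lowers the order, and the expression vanishes. For
$h=B(\Phi,\partial^n\Phi)$ the differential $h\,dz^n$ is globally
defined, and
$$
\bar\partial h=B(\bar\partial\Phi,\partial^n\Phi)
=\partial B(\bar\partial\Phi,\partial^{n-1}\Phi)
-B(\partial\bar\partial\Phi,\partial^{n-1}\Phi)=0 .
$$
The sphere has no nonzero holomorphic $n$-differentials, so $h=0$, and
the case $a=0$ is conjugate. By unique continuation the derivatives of
$\Phi$ at a point span $\R^k$. Hence $B=0$.

A conformal change of the metric with $u\,dA$ fixed preserves $N$ and
$m$. So we may take $S^2=\C\cup\{\infty\}$ with a metric equal to
$|dz|^2$ for $|z|<1$. Identify a disc in $M$ conformally with
$\{|\zeta|>1/2\}\cup\{\infty\}$. Fix a conformal metric $g$ on
$M\setminus\{\infty\}$ equal to $|d\zeta|^2$ for $|\zeta|>1$, and put
$z=\varepsilon\zeta$. Give $M$ the metric of the sphere on
$\{|z|>\varepsilon\}$ and the metric $\varepsilon^2g$ on the remaining
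piece. This metric is conformal to the original one. For a symmetric
matrix $T$ take the potential $u_0+\sum T_{il}\varphi_i\varphi_l$, cut
off to zero in the annulus $\varepsilon<|z|<2\varepsilon$.

As $\varepsilon\to0$, the eigenvalues and the spectral projections
converge to those on the sphere, uniformly for bounded $T$. This follows
from the min-max principle and two standard facts. Functions vanishing
near $z=0$ are dense in $H^1(S^2)$. For functions bounded in $H^1(M)$,
the restrictions to $\{|z|>\varepsilon\}$ extend boundedly to
$H^1(S^2)$, and the $L_2$-norms on the remaining piece tend to zero by
the Poincar\'e inequality.

For small $T$ and $\varepsilon$ let $\Pi$ be the spectral projection
corresponding to $\lambda_k,\dots,\lambda_{2k-1}$. Extend $\varphi_i$ by
zero to the remaining piece. The functions $\Pi\varphi_i$ form a basis
of the range of $\Pi$; let $F_\varepsilon(T)$ be the matrix of $Q$ in
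this basis. The maps $F_\varepsilon$ are continuous and converge
uniformly near $T=0$ to the corresponding map $F_0$ of the sphere. We
have $F_0(0)=0$, and the differential of $F_0$ at $0$ is
$$
T\longmapsto\Big(\sum_{i,l}T_{il}\int_{S^2}
\varphi_i\varphi_l\varphi_{i'}\varphi_{l'}\,dA\Big)_{i',l'} .
$$
It is invertible because the products are independent. By degree theory
$F_\varepsilon$ has a zero for small $\varepsilon$. This gives a smooth
potential on $M$ with $\lambda_k=\dots=\lambda_{2k-1}=0$.

Combine this example with Theorem \ref{t1} for $L-\lambda_k$, which has
at most $k-1$ negative eigenvalues, and estimate $m$ under the logarithm
by Besson's bound. We arrive at the following result.

\begin{theorem}\label{t2}
For every closed connected oriented Riemannian surface $M$ of genus
$\gamma$ and every $k\ge3$,
$$
k\le m_k(M)\le k+1+216\,\gamma\log(2k+4\gamma).
$$
In particular, $m_k(M)/k\to1$ as $k\to\infty$.
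\end{theorem}

The logarithm counts the Moutard transformations used in the proof, and
we conjecture that in fact $m_k(M)\le k+C(\gamma+1)$ with an absolute
constant $C$. We also expect $m_k(M)/k\to1$ on non-orientable surfaces.
Our proof does not cover them, because there $W$ changes sign with the
orientation.

\end{document}
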